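\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[On the Hodge-theoretic origin of algebraic relations]{On the Hodge-theoretic origin of algebraic relations between solutions of differential equations}
\author{Claude}
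\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex local system with simple monodromy group on a quasi-projective variety comes from an integral variation of Hodge structure as soon as its monodromy drops to an infinite proper subgroup on a Zariski dense set of subvarieties. A version for semisimple groups also holds. We deduce a revised form of Hrushovski's question on trivial strongly minimal sets: if such an equation is not $\aleph_0$-categorical, then the monodromy of each of its homogeneous first integrals comes from an integral variation of Hodge structure. We then show that this conclusion cannot be strengthened to arithmeticity. We construct a trivial strongly minimal set which is not $\aleph_0$-categorical and whose monodromy group is a non-arithmetic lattice, addressing a problem of Freitag, Le\'on S\'anchez, Li, and Nagloo.
\end{abstract}

\maketitle
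\tableofcontents

\section{Introduction}

In \cite{FLLN} it is shown that an order one differential equation of general type has infinitely many independent solutions in the differential closure. Behind this lies a theorem of Hrushovski: such an equation is $\aleph_0$-categorical. That is, it has finitely many algebraic solutions, and only finitely many solutions are algebraic over any given one.

In higher order the role of general type is played by the geometrically trivial strongly minimal sets, and Hrushovski \cite{Hr} asked whether these too are $\aleph_0$-categorical. The equation of the $j$-function is a counterexample \cite{FS}. Among the Schwarzian equations of genus zero Fuchsian groups, the counterexamples are exactly those of the arithmetic groups \cite{CFN}. This leads to two problems.

\begin{prob}\label{problem} \cite[Section 4]{FLLN}
\begin{enumerate}
\item Give a corrected form of Hrushovski's question.
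\item Find a trivial strongly minimal set which is not $\aleph_0$-categorical and does not come from an arithmetic group.
\end{enumerate}
\end{prob}

Algebraic solutions and algebraic relations between solutions are subvarieties along which monodromy drops. Our main theorem says when there can be many such subvarieties. We next give the notation needed to state it.

Let $S$ be a smooth connected quasi-projective complex variety, $G$ a nontrivial connected semisimple complex group of adjoint type, and $\rho:\pi_1(S)\to G$ a homomorphism with Zariski dense image. For an irreducible subvariety $Z\subset S$, let $G_Z$ be the Zariski closure of the image of $\pi_1(Z^{sm})$. We call $Z$ \emph{special} if $G_Z$ has infinite image in every simple factor of $G$ and contains none of the simple factors. When $G$ is simple, this just says that $G_Z$ is infinite and $G_Z\neq G$.

A complex local system is of \emph{Hodge type} if the eigenvalues of its monodromy are algebraic integers and each of its conjugates under $Aut(\m C)$ underlies a polarizable complex variation of Hodge structure. By the argument of \cite[Theorem 5]{Sim}, these are exactly the direct factors of polarizable integral variations of Hodge structure. We say that $\rho$ is of Hodge type if $\Ad\circ\rho$ is.

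\begin{thm}\label{main}
If the union of the special subvarieties is Zariski dense in $S$, then $\rho$ is of Hodge type.
\end{thm}

For integral variations of Hodge structure, special subvarieties can indeed be dense. Noether--Lefschetz loci and Hecke correspondences give examples, and their distribution is the subject of \cite{KO,BKU}. Theorem \ref{main} is a converse in which nothing further is assumed about $\rho$: no rigidity, no Hodge structure, and no condition at infinity. Its closest predecessors concern lattices. They are Margulis's commensurator theorem \cite{Mar} and the arithmeticity of ball quotients with infinitely many maximal totally geodesic subvarieties \cite{BFMS,BUl}.

The contrapositive is a big monodromy theorem. If $G$ is simple and one eigenvalue of $\Ad\circ\rho$ is not an algebraic integer, then \emph{every} curve not contained in a fixed proper closed subset of $S$ has either finite or Zariski dense monodromy. For a result of this shape for particular families, see \cite{LS}. We prove Theorem \ref{main} in Sections \ref{curves} and \ref{proofmain}.

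In Section \ref{hrushovski} we apply it to equations over $k=\m C(t)^{alg}$. A \emph{homogeneous first integral} of an equation is, roughly, a multivalued first integral with values in a homogeneous space $G/H$ and with Zariski dense monodromy in $G$ (see Definition \ref{hfi}). For example, the generic solutions of the Schwarzian equation of a Fuchsian group $\Gamma$ have the form $j_\Gamma(gt)$. Then $g\in PGL_2(\m C)$ is a homogeneous first integral with monodromy $\Gamma$.

\begin{thm}\label{revised}
Let $X$ be a geometrically trivial strongly minimal set over $k$, of any order. If $X$ is not $\aleph_0$-categorical, then the monodromy of every homogeneous first integral of $X$ is of Hodge type.
\end{thm}

This answers part (1) of Problem \ref{problem} for equations having a homogeneous first integral. It gives no information on those having none. In Section \ref{example} we show that ``of Hodge type'' cannot be replaced by ``arithmetic''.

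\begin{thm}\label{nonarith}
There is a geometrically trivial strongly minimal set $X$ of order six over $\m C(t)$ with infinitely many algebraic solutions. In particular, $X$ is not $\aleph_0$-categorical. It has a homogeneous first integral, and the monodromy group of any homogeneous first integral of $X$ is abstractly commensurable with a non-arithmetic lattice $\Gamma<PU(3,1)$.
\end{thm}

It follows that $X$ is orthogonal to every minimal type over $k$ having a homogeneous first integral whose monodromy group is an arithmetic lattice. In this sense it solves part (2) of Problem \ref{problem}. The group $\Gamma$ does embed with infinite index in an arithmetic group, and Theorem \ref{revised} shows that this much is unavoidable.

\section{Notions from model theory and Hodge theory}\label{prelim}

We work in DCF$_0$ and use \cite{GST} for stability theory. A strongly minimal set $X$ over $k$ is \emph{geometrically trivial} if every pairwise independent set of nonalgebraic elements is independent. It is \emph{$\aleph_0$-categorical} if $X\cap\acl(k,A)$ is finite for every finite $A\subset X$. The generic type of a trivial set is orthogonal to the constants. A minimal type over $k$ which is nonorthogonal to it is interalgebraic with it.

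Varieties are complex and quasi-projective. If $W\to W'$ is a dominant morphism of smooth connected varieties, the image of $\pi_1(W)$ has finite index in $\pi_1(W')$. We use this without comment.

Let $N$ be a connected algebraic subgroup of a product of simple adjoint groups, surjecting onto each of them. Two factors are \emph{linked} if $N$ projects onto the graph of an isomorphism between them. By Goursat's lemma, linking is an equivalence relation, and $N$ is the product of one simple group for each class. When we speak of linking on a variety, $N$ is the identity component of the Zariski closure of the monodromy.

\subsection{Flat bundles}
Let $P$ be an algebraic principal bundle with flat connection on an irreducible variety $Y$, for a linear algebraic group $G$. Let $M$ be a smooth $G$-variety and $y$ an algebraic section of $P\times^GM$. Its covariant derivative $\nabla y$ maps $TY$ to the vertical tangent bundle along $y$, and $\ker\nabla y$ is a foliation. The following is a form of the Ax--Schanuel theorem of \cite{BCFN}, and we include their argument.

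\begin{lem}\label{AS}
There are a smooth dense open $Y^\circ\subset Y$ on which $\nabla y$ has constant rank, and a smooth morphism $q:Y^\circ\to B$ which is topologically a fiber bundle with connected fibers, such that:
\begin{enumerate}
\item $q$ is constant on the leaves of $\ker\nabla y$, and a very general leaf is Zariski dense in its fiber;
\item at each point of $Y^\circ$ the image of $\nabla y$ contains $[\mf n,\mf n]\cdot y$, where $\mf n$ is the Lie algebra of the Zariski closure of the monodromy of the fiber through that point.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\m C(B)$ be the field of rational first integrals of the foliation. After shrinking, (1) holds by \cite{Bon}.

Fix a leaf which is dense in its fiber $Y_b$, lift it horizontally to $L\subset P$, and let $Q$ be the Zariski closure of $L$. The equivariant map $P\to M$ defined by $y$ is constant on $L$, hence on $Q$. So if $\Omega$ is the connection form, the image of $\nabla y$ contains $\Omega(TQ)\cdot y$.

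Restrict to a smooth dense open subset of $Q$ on which $\Omega$ has constant rank. The equation $d\Omega+\frac12[\Omega,\Omega]=0$ shows that $\Omega$ is invariant under the flows tangent to its kernel. So the subspace $\Omega(TQ)$ of the Lie algebra of $G$ is constant along $L$, and by density it is a constant subspace $\mf a$. The same equation shows that $\mf a$ is a subalgebra.

The pullback of $P$ to $Q$ has a section with connection form in $\mf a$, so its monodromy lies in the analytic subgroup generated by $\exp\mf a$. As $Q$ dominates $Y_b$, the algebraic hull $\bar{\mf a}$ of $\mf a$ contains $\mf n$. By Chevalley's theorem, $[\mf n,\mf n]\subset[\bar{\mf a},\bar{\mf a}]=[\mf a,\mf a]\subset\mf a$. This proves (2) on a subset of $Y^\circ$ which is dense in the Euclidean topology. The fundamental group of a fiber has normal image in $\pi_1(Y^\circ)$, so the algebras $\mf n$ form a flat subbundle, and (2) holds everywhere by continuity.
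\end{proof}

\subsection{Hodge theory}
We write VHS for a polarizable complex variation of Hodge structure. A local system is \emph{quasi-unipotent} if its local monodromies at infinity are. The base is always smooth and connected.

\begin{fact}\label{classical} \cite{Sch,De87,SZ}
\begin{enumerate}
\item A VHS is a direct sum of variations on irreducible local systems, and an irreducible local system carries at most one Hodge decomposition up to a shift. The Lie algebra of the monodromy group of a VHS $\m V$ is a subvariation of $\End\m V$.
\item The Hodge bundles of an admissible real variation of mixed Hodge structure are algebraic subbundles of the associated regular connection. On a curve, the global flat sections form a constant subvariation.
\end{enumerate}
\end{fact}

\begin{fact}\label{scaling} \cite{Mo06,Mo07}, \cite[Section 7]{BBT}
Pullbacks of semisimple local systems are semisimple. Scaling the Higgs field defines an action $\m V\mapsto\m V_\tau$ of $\m R_{>0}$ on isomorphism classes of semisimple local systems. It commutes with pullbacks, direct sums and determinants, and its fixed points are the local systems underlying a VHS. If $\m V$ is quasi-unipotent, then $\m V_\tau$ has the same local eigenvalues as $\m V$, and for some sequence $\tau_n\to0$ the $\m V_{\tau_n}$ converge in the character variety to a quasi-unipotent VHS.
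\end{fact}

For unipotent local monodromy on a curve, the last assertion follows from the homeomorphism between the Betti and Dolbeault moduli spaces \cite[Theorem 1.12]{BBT} and the properness of the Hitchin map. One reduces to this case by passing to a finite \'etale cover and then to a curve whose fundamental group surjects. Both restriction maps are finite on character varieties, and both detect the property of underlying a VHS.

\begin{fact}\label{bbt} \cite[Theorems 1.11, 1.8 and 1.3]{BBT}
\begin{enumerate}
\item Let $Z_1,\dots,Z_l$ be smooth curves mapping to $S$. Let $R\subset\Hom(\pi_1(S),SL_r)$ be the closed set of representations in which each $\pi_1(Z_i)$ fixes a nonzero vector. Then the quasi-unipotent representations are Zariski dense in $R$.
\item A deformation of a quasi-unipotent VHS over $\m C[\ep]/\ep^m$ embeds, as a complex local system, in the complexification of an admissible real variation of mixed Hodge structure.
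\item If a semisimple local system on $S$ has infinite monodromy, there is a nonconstant morphism from $S$ to a variety which contracts every curve with finite monodromy.
\end{enumerate}
\end{fact}

We indicate how (1) and (2) are read off from the cited statements. Theorem 1.11 of \cite{BBT}, which extends \cite{EK}, applies to a set of local systems all of whose conjugates, formed through the Riemann--Hilbert correspondence, are $\bar{\m Q}$-constructible. The set $R$ is defined over $\m Q$, and its conjugates are the sets defined in the same way by the conjugate curves.

Theorem 1.8 of \cite{BBT}, which extends \cite{ES}, makes the miniversal deformation of a quasi-unipotent VHS into a pro-object of admissible complex variations of mixed Hodge structure. The dual of the deformation in (2) is thus a quotient of such a variation. One dualizes and adds the complex conjugate.

\section{Curves and variations of mixed Hodge structure}\label{curves}

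Let $\pi=\pi_1(S)$. We fix smooth connected locally closed curves $Z_1,Z_2,\ldots$ in $S$ such that \emph{every infinite subfamily is Zariski dense}. Any Zariski dense family of curves contains such a sequence. Indeed, take a countable dense subfamily, defined over a countable algebraically closed field, and choose $Z_i$ not contained in any of the first $i$ proper subvarieties over that field. Let $\Delta_i\subset\pi$ be the image of $\pi_1(Z_i)$, which is defined up to conjugacy.

The point of the next result is that neither the group $\Pi$ nor the bound depends on $\m W$.

\begin{prop}\label{uniform}
There is a morphism $U\to S$ from a smooth connected variety such that the image $\Pi\subset\pi$ of $\pi_1(U)$ has the following properties.
\begin{enumerate}
\item The normalizer of $\Pi$ has finite index in $\pi$.
\item Let $\m W$ be an admissible real variation of mixed Hodge structure on $S$, and let $\mf u$ be the Lie algebra of the unipotent radical of the Zariski closure of $\Pi$ in $GL(\m W_{\m C})$. Then some $\Delta_i$ has a conjugate $\Delta\subset\Pi$ such that
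$$\dim\,[\mf u,\mf u]\,w\le 2\dim S\qquad\text{for every $w\in\m W_{\m C}$ fixed by $\Delta$.}$$
\end{enumerate}
\end{prop}

\begin{proof}
By a \emph{lifting} we mean a flat algebraic vector bundle $\mc E$ on $S$ together with flat algebraic sections $e_i$ of $\mc E|_{Z_i}$, for $i$ in an infinite set, such that all infinite subfamilies of the curves $e_i(Z_i)$ have the same Zariski closure $Y$ in the total space of $\mc E$. Then $Y$ is irreducible and dominates $S$. By Noetherianity, any infinite family of flat sections has a subfamily which is a lifting.

Let $y$ be the tautological section of $\mc E$ over $Y$. The foliation $\ker\nabla y$ consists of the horizontal vectors tangent to $Y$, so it injects into $TS$. Choose a lifting for which its generic rank is minimal. Let $U$ be a fiber of the map $q$ given by Lemma \ref{AS}. Then $\Pi$ is normalized by the image of $\pi_1(Y^\circ)$, which proves (1).

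Now let $\m W$ be given, with flat bundle $\mc W$, and put $I_i=H^0(Z_i,\m W_{\m C})$. By Fact \ref{classical}(2), $I_i$ is a constant real mixed Hodge substructure along $Z_i$. Passing to a subfamily, we may assume that the numbers $\dim F^pI_i$ do not depend on $i$. A basis of $I_i$ adapted to the Hodge filtration is then a flat section $w_i$ of $\mc W^{\oplus h}|_{Z_i}$ lying in a fixed algebraic subbundle
$$\mc T=F^{p_1}\mc W\oplus\cdots\oplus F^{p_h}\mc W .$$
Passing to a further subfamily, the pairs $(e_i,w_i)$ form a lifting. Its closure $Y'\subset Y\times_S\mc T$ dominates $Y$. Write $(y,y')$ for the tautological section. Apply Lemma \ref{AS} to get $q'$, defined on an open set $Y'^\circ$ which we take to lie over $Y^\circ$. Let $\Pi'\subset\pi$ be the image of the fundamental group of a fiber of $q'$.

The foliation on $Y'$ injects into the foliation on $Y$, so by minimality they have the same rank. Hence a very general leaf in $Y'$ maps onto an open part of a very general leaf in $Y$. By Lemma \ref{AS}(1), a very general fiber of $q'$ dominates a fiber of $q$. So, after conjugation, $\Pi'$ has finite index in $\Pi$, and the two groups give the same algebra $\mf u$.

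Some curve $(e_i,w_i)(Z_i)$ meets $Y'^\circ$, say at a point $z$ over $s\in S$. This curve is horizontal, so its part in $Y'^\circ$ lies in a fiber of $q'$. Therefore $\Pi'$ contains the corresponding conjugate $\Delta$ of $\Delta_i$.

As $y'$ is a section of $\mc T$, the class of $\nabla_\xi y'$ modulo $\mc T$ depends only on the image of $\xi$ in $TS$. By Lemma \ref{AS}(2), the space $A=[\mf u,\mf u]\cdot y'(z)$ therefore satisfies
\begin{equation}\label{sff}
\dim A/(A\cap\mc T_s)\le\dim S .
\end{equation}
Using the chosen basis, identify $\mc W_s^{\oplus h}$ with the real mixed Hodge structure $\Hom(I_i,\mc W_s)$. Then $\mc T_s=F^0$, and $y'(z)$ is the inclusion of $I_i$.

The algebra $\mf u$ is defined over $\m R$. The graded pieces of the weight filtration of $\m W$ are semisimple for $\pi$, hence for $\Pi$ by (1) and Clifford's theorem. So $\mf u$ lowers weights. Thus $A$ is stable under complex conjugation and lies in $W_{-1}$. Since $F^0\cap\overline{F^0}\cap W_{-1}=0$, we get $\dim(A\cap F^0)\le\frac12\dim A$. By \eqref{sff}, $\dim A\le2\dim S$. Finally, for $w\in I_i$ the space $[\mf u,\mf u]w$ is the image of $A$ under evaluation at $w$.
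\end{proof}

\section{Local systems with many special subvarieties}\label{proofmain}

We keep the curves $Z_i$ and the group $\Pi$ of Section \ref{curves}, and we fix a rank $r$. A representation of $\pi$ of rank $r$ is \emph{good} if every finite index subgroup of $\Pi$ acts absolutely irreducibly.

It is enough to test subgroups of index bounded in terms of $r$. Indeed, suppose that an algebraic group acts irreducibly but its identity component does not. If the identity component has several isotypic components, their stabilizers have index at most $r$. Otherwise the space is $A\otimes B$, where $A$ is irreducible for the identity component, $\dim B>1$, and the group has finite image in $PGL(B)$. By Jordan's theorem, a subgroup of bounded index then fixes a line in $B$.

Since $\Pi$ is finitely generated, it follows that a single finite index subgroup detects goodness. Take a Lefschetz curve in the corresponding cover of $U$. We obtain a smooth connected curve $Z_0\to S$ such that \emph{a local system of rank $r$ is good if and only if it is irreducible on $Z_0$}. In particular, goodness is a Zariski open condition.

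Let $R\subset\Hom(\pi,SL_r)$ be the closed set of representations in which every $\Delta_i$, $i\geq1$, fixes a nonzero vector. By Noetherianity it is defined by finitely many curves $Z_1,\dots,Z_l$. Let $\Phi$ be the set of isomorphism classes of good points of $R$. Theorem \ref{main} will follow from the next result.

\begin{thm}\label{finite}
The set $\Phi$ is finite, and its elements are of Hodge type.
\end{thm}

\subsection{Rigidity}
Put $\mc O=\m C[[\ep]]$ and $K=\m C((\ep))$. A vector of $\mc O^r$ is \emph{primitive} if it is nonzero modulo $\ep$.

\begin{lem}\label{grouplemma}
Let $\sigma:\pi\to SL_r(\mc O)$ be good over $K$. Let $N_m$ be the Zariski closure of the image of $\Pi$ in the complex algebraic group $SL_r(\mc O/\ep^m)$, and let $\mf u_m$ be the Lie algebra of its unipotent radical. Suppose there is a constant $c$ such that for every $m$ some primitive vector $w$ satisfies
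$$\dim_{\m C}\,[\mf u_m,\mf u_m]\,(w\bmod\ep^m)\le c .$$
Then all traces of $\sigma$ lie in $\m C$.
\end{lem}

\begin{proof}
First note that $\sigma(\Pi)$ normalizes no nonzero abelian subalgebra of $\mf{sl}_r(K)$. A finite index subgroup would preserve a joint eigenspace over $K^{alg}$, so the subalgebra would consist of scalars of trace zero.

The maps $N_{m+1}\to N_m$ are surjective. Let $\mf n\subset\mf{sl}_r(\mc O)$ be the inverse limit of the Lie algebras of the $N_m$, and put $\mf n^+=\mf n\cap\ep\,\mf{sl}_r(\mc O)$. Both are complex Lie algebras, normalized by the normalizer $\pi'$ of $\Pi$. The algebra $\mf n^+$ maps onto the Lie algebra of $\ker(N_m\to N_1)$, which is contained in $\mf u_m$.

Suppose that $\mf n^+\ne0$, and let $\mf c_j\subset\ep^j\mf{sl}_r(\mc O)$ be the terms of its lower central series. None of them is zero, since the last nonzero one would be abelian. The common kernel of $\mf c_j$ in $K^r$ is stable under $\Pi$, so it is zero. Hence finitely many elements of $\mf c_j$ define an injective map from $K^r$ to a power of $K^r$. It follows that there is an integer $a_j$ such that, for \emph{every} primitive $w$, some $\xi\in\mf c_j$ satisfies
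$$j\le\operatorname{ord}_\ep(\xi w)\le a_j .$$
Put $j_0=2$ and $j_{i+1}=a_{j_i}+1$. For every primitive $w$, the space $[\mf n^+,\mf n^+]w$ contains $c+1$ vectors of distinct orders, all less than $j_{c+1}$. This contradicts the hypothesis for $m=j_{c+1}$.

So $\mf n^+=0$, and all the maps $N_m\to N_1$ are isomorphisms. The algebra $\mf n$ is finite dimensional, and by the first paragraph it is semisimple. Let $\Pi_0\subset\Pi$ be the preimage of the identity component of $N_1$. If a subspace of $K^r$ is stable under $\mf n$, then its intersection with $\mc O^r$ is stable under $\Pi_0$ modulo every $\ep^m$, so the subspace is stable under $\Pi_0$. Thus $\mf n$ acts irreducibly, and $K^r\cong V\otimes_{\m C}K$ for an irreducible complex $\mf n$-module $V$.

For $\gamma\in\pi'$, the element $\sigma(\gamma)$ normalizes the algebra $\End_{\m C}(V)$ generated by $\mf n$. By the Skolem--Noether theorem it lies in $K^*\cdot GL(V)$, and since its determinant is $1$ it lies in $GL(V)$. Every element of $\pi$ has a power in $\pi'$, so all eigenvalues of $\sigma$ lie in $\m C$.
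\end{proof}

\begin{prop}\label{rigid}
If an irreducible component of $R$ contains a good point and a quasi-unipotent VHS, then all of its points have the same character.
\end{prop}

\begin{proof}
Choose an irreducible curve in the component passing through these two points and an arbitrary third point. Normalize it and complete at a point above the VHS. This gives $\sigma:\pi\to SL_r(\mc O)$, which is good over $K$ because goodness is open. Every conjugate of every $\Delta_i$ fixes a nonzero vector of $K^r$, and hence a primitive vector.

By Fact \ref{bbt}(2), $\sigma\bmod\ep^m$ embeds in $\m W_{\m C}$ for an admissible real variation $\m W$. The Zariski closure of $\Pi$ in $GL(\m W_{\m C})$ surjects onto $N_m$, so its unipotent radical surjects onto that of $N_m$. Proposition \ref{uniform} now gives the hypothesis of Lemma \ref{grouplemma} with $c=2\dim S$. So the character is constant along the curve.
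\end{proof}

\begin{cor}\label{finitevhs}
The set $\Phi$ is finite, and each of its elements underlies a VHS.
\end{cor}

\begin{proof}
Let $R'$ be a component of $R$ containing a good point. By Fact \ref{bbt}(1) it contains a good quasi-unipotent point $\m V$. By Fact \ref{scaling}, every $\m V_\tau$ has trivial determinant, has a trivial summand on each $Z_i$ with $i\geq 1$, and is irreducible on $Z_0$. So $\m V_\tau$ is again a good point of $R$.

Take a sequence $\m V_{\tau_n}$ converging to a quasi-unipotent VHS $\m V_0$. Some component of $R$ contains infinitely many of its terms. That component is closed and stable under conjugation, so it contains $\m V_0$. By Proposition \ref{rigid}, $\m V_{\tau_n}\cong\m V_0$ for some $n$. As $\m V_0$ is fixed by the action, $\m V\cong\m V_0$.

Thus $R'$ itself contains a quasi-unipotent VHS. By Proposition \ref{rigid} again, all points of $R'$ are isomorphic to $\m V$.
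\end{proof}

\subsection{Integrality}
We now use the counting argument of Esnault and Groechenig \cite{EG}. It applies because $\Phi$ is finite and is defined by conditions on finitely many curves.

\begin{proof}[Proof of Theorem \ref{finite}]
The group $Aut(\m C)$ permutes $\Phi$. So all conjugates of elements of $\Phi$ underlie a VHS, and all elements of $\Phi$ are defined over a number field. As $\pi$ is finitely generated, there is a prime $\ell$ at which they are all integral. Let $\ell'$ be any prime, and fix isomorphisms $\bar{\m Q}_\ell\cong\m C\cong\bar{\m Q}_{\ell'}$. It suffices to show that the elements of $\Phi$ extend to continuous $\ell'$-adic representations of the profinite completion of $\pi$.

Spread out $S,Z_0,\dots,Z_l$, the maps between them, and good compactifications, over a finitely generated ring. Specialize to a finite field $\m F_q$ of characteristic $p\neq\ell,\ell'$, where $p$ does not divide the orders of the $\ell$-adic monodromy groups of the elements of $\Phi$. For $\lambda\in\{\ell,\ell'\}$, let $\Phi_\lambda$ be the set of classes of tame lisse $\bar{\m Q}_\lambda$-sheaves $\mc V$ of rank $r$ on $S_{\bar{\m F}_q}$, with trivial determinant, such that $\mc V$ is irreducible on $Z_0$ and has a nonzero section on each of $Z_1,\dots,Z_l$.

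Grothendieck's specialization map to the tame fundamental group is surjective, is functorial, and is an isomorphism on prime-to-$p$ quotients. It gives injections $\Phi_\lambda\to\Phi$, and $\Phi_\ell\to\Phi$ is bijective. We will construct an injection $\Phi_\ell\to\Phi_{\ell'}$. Then $\Phi_{\ell'}\to\Phi$ is bijective, which is what we need.

Frobenius permutes the finite set $\Phi_\ell$. After enlarging $q$, each of its elements therefore descends to a lisse sheaf $\mc V$ on $S_{\m F_q}$ with trivial determinant \cite[1.3.14]{De80}. By \cite{Laf,De12,Dr}, $\mc V$ is pure of weight zero and has an $\ell'$-adic companion $\mc V'$, that is, a lisse sheaf with the same characteristic polynomials of Frobenius. The companion has trivial determinant and is tame, as in \cite{EG}.

A pure sheaf of weight zero on a smooth curve is geometrically semisimple. The dimension of its space of geometric sections is the number of poles of its $L$-function of absolute value $q^{-1}$ \cite{De80}. Applying this to $\mc V$ on $Z_1,\dots,Z_l$ and to $\End\mc V$ on $Z_0$, we see that $\mc V'$ defines an element of $\Phi_{\ell'}$.

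If two of these companions are geometrically isomorphic, then they differ by a character of $Gal(\bar{\m F}_q/\m F_q)$ of order dividing $r$. By the Chebotarev density theorem the same holds for the original sheaves. So the map $\Phi_\ell\to\Phi_{\ell'}$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the Lefschetz theorem, each special subvariety contains a Zariski dense family of smooth curves with the same monodromy. So the special curves are Zariski dense. Fix a simple factor $G_1$ of $G$, with Lie algebra $\mf g_1\subset\mf g$. It suffices to show that the local system $\mf g_1$ is of Hodge type.

Let $Z$ be a special curve and $\mf h$ the Lie algebra of $G_Z$. By Fact \ref{scaling} there is a $G_Z$-equivariant projector $e\in\End\mf g$ with image $\mf h$. If $G_1$ fixed $e$, then $[\mf g_1,\mf h]$ would be an ideal of $\mf g_1$ contained in $\mf h$. This ideal is nonzero because $\mf h$ has nonzero image in $\mf g_1$, so we would have $\mf g_1\subset\mf h$, which is excluded.

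Hence, in a fixed decomposition of $\End\mf g$ into irreducible $G$-modules, there is a summand $T$ on which $G_1$ acts nontrivially and in which $G_Z$ fixes a nonzero vector. One and the same $T$ serves for a Zariski dense family of special curves. Choose the sequence $Z_i$ of Section \ref{curves} from this family, and put $r=\dim T$.

The group $\Pi$ contains a conjugate of some $\Delta_i$, so it has infinite image in every simple factor of $G$. Its Zariski closure is normal in $G$, so $\Pi$ is Zariski dense. As $G$ is connected, the local system $T$ is good, and so it belongs to $\Phi$. By Theorem \ref{finite} it is of Hodge type. Hence so is the direct summand $\mf g_1$ of $\End T$.
\end{proof}

\subsection{Some remarks on the proof of Theorem \ref{main}}
Passing to the Zariski closure of horizontal lifts and applying Ax--Schanuel is the method used for the geometric Zilber--Pink theorems \cite{BKU,BUr}. There the integral variation is part of the data. In \cite{BUl} it is constructed from the rigidity of a lattice, and the special subvarieties are analyzed afterwards. Here the order is reversed. The bound of Proposition \ref{uniform} is uniform over all mixed variations, so it can be applied to every infinitesimal neighborhood in a deformation space at once, and this is what produces the rigidity.

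\section{Trivial strongly minimal sets and Hrushovski's question}\label{hrushovski}

Let $p=\tp(a/k)$ have finite order $n$. A \emph{model} of $p$ is a smooth variety $\mc X$ whose function field is a differential subfield of $k\langle a\rangle^{alg}$ which contains $\m C(t)$ and over which $k\langle a\rangle^{alg}$ is algebraic. Thus $\dim\mc X=n+1$. Shrinking $\mc X$, we assume that $t$ is regular and that the derivation is a regular vector field $v$, with $v(t)=1$. If $p$ is orthogonal to the constants, $v$ has no nonconstant rational first integral.

\begin{defn}\label{hfi}
Let $G$ be a nontrivial connected semisimple adjoint group and $H$ a closed subgroup containing no simple factor of $G$. A \emph{homogeneous first integral} of $p$ with values in $G/H$ consists of an algebraic flat principal $G$-bundle $P$ on a model $\mc X$ and an algebraic section $y$ of $P/H$ such that:
\begin{enumerate}
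\item $\nabla_vy=0$;
\item the monodromy of $P$ on a component of a general fiber of $t$ is Zariski dense in $G$.
\end{enumerate}
Its \emph{monodromy} is the representation $\rho:\pi_1(\mc X)\to G$ of $P$.
\end{defn}

On the universal cover, $y$ becomes a $\rho$-equivariant holomorphic map to $G/H$ which is constant along solutions. We do not require that it separate solutions. By Fact \ref{scaling}, shrinking $\mc X$ does not affect whether $\rho$ is of Hodge type.

\begin{proof}[Proof of Theorem \ref{revised}]
Let $p=\tp(a/k)$ be the generic type of $X$ and $(P,y)$ a homogeneous first integral on $\mc X$. By triviality, either $X(k)$ is infinite, or $\acl(k,a)$ contains infinitely many realizations of $p$.

Suppose that $X(k)$ is infinite. By strong minimality, the algebraic solutions give a Zariski dense family of $v$-invariant curves in $\mc X$. The section $y$ is horizontal on each of them, so its monodromy lies in a conjugate of $H$.

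The curves with finite monodromy in a given simple factor of $G$ are not Zariski dense. Otherwise Fact \ref{bbt}(3) would give a nonconstant rational function which is constant on a dense family of trajectories, and this would be a first integral of $v$. So the special curves are dense, and Theorem \ref{main} applies.

Suppose now that $\acl(k,a)$ contains distinct realizations $b_1,b_2,\ldots$ of $p$. Replacing $p$ by an interalgebraic type, we may assume that the $b_i$ are generic points of $\mc X$. They lie over the generic point of the curve $B$ with function field $k\cap\m C(\mc X)$.

Let $W\subset\mc X^m$ be the locus of $(b_1,\dots,b_m)$ over $\m C$, and let $N\subset G^m$ be its connected monodromy group. As $W$ is generically finite over each factor, $N$ surjects onto each copy of $G$ and is semisimple. Moreover $v$ has no nonconstant rational first integral on $W$. So in Lemma \ref{AS}, applied to the section $(y_1,\dots,y_m)$, the map $q$ is constant. It follows that $N$ has an orbit of dimension at most $n$ in $(G/H)^m$.

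Since $H$ contains no simple factor, $N$ acts faithfully on this orbit. Hence $N$ has rank at most $n$, and the simple factors of $G^m$ fall into at most $n$ linking classes, however large $m$ is. By the pigeonhole principle we may pass to a subsequence such that, for all $i$, each simple factor of the $i$th copy of $G$ is linked to the same factor of the first copy.

Shrink $\mc X$ so that $\mc X\times_B\mc X$ is smooth and irreducible. By Definition \ref{hfi}(2), the monodromy $(\rho,\rho)$ on it is Zariski dense in $G\times G$. The connected monodromy group of the locus $Z_i$ of $(b_1,b_i)$ is the graph of an automorphism of $G$, so $Z_i$ is special.

The Zariski closure of $\{b_i\}$ over $\acl(k,a)$ has a positive dimensional component which is invariant under the derivation and contains a realization of $p$. As $p$ is minimal, this component is the whole generic fiber of $\mc X\to B$. So the $Z_i$ are Zariski dense in $\mc X\times_B\mc X$. By Theorem \ref{main}, $(\rho,\rho)$ is of Hodge type. Restricting to the diagonal, so is $\rho$.
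\end{proof}

We obtain a higher order version of the existence statement of \cite{FLLN}.

\begin{cor}\label{diffclosure}
Let $X$ be a trivial strongly minimal set over $k$ with a homogeneous first integral whose monodromy is not of Hodge type. Then $X$ has infinitely many independent solutions in the differential closure of $k$.
\end{cor}

\begin{proof}
The set $X(k^{\mathrm{diff}})$ is infinite. By Theorem \ref{revised} it is not algebraic over $k$ and any finite subset of itself.
\end{proof}

\section{On the optimality of Theorem \ref{revised}}\label{example}

Let $S=\mc M_{0,6}$, with coordinates $(t,x_1,x_2)$. Put $f=z(z-1)(z-t)(z-x_1)$, and consider the Lauricella functions
\begin{equation}\label{lauricella}
\int f^{-1/4}(z-x_2)^{-5/12}\,dz\qquad\text{and}\qquad\int f^{-1/4}(z-x_2)^{-1/12}\,dz .
\end{equation}
Their weights are $\frac1{12}(3,3,3,3,5,7)$ and $\frac1{12}(3,3,3,3,1,11)$. As the cycle of integration varies, each spans a four dimensional space of functions. Our equation will describe the curves of common zeros of a function from the first space and a function from the second.

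We recall what we need from \cite{DM}. Let $E=\m Q(\zeta)$, with $\zeta$ a primitive twelfth root of unity. The primitive part of the first cohomology of the curves $w^{12}=f^3(z-x_2)^5$ is a polarizable rational variation of Hodge structure $\m H$, of rank four over $E$. Its complexification is $\m V_1\oplus\m V_2\oplus\overline{\m V}_1\oplus\overline{\m V}_2$, where $\m V_1$ and $\m V_2$ are conjugate under $\zeta\mapsto\zeta^5$.

Each $\m V_j$ has Hodge numbers $(1,3)$, and its Hodge line $F_j$ is spanned by the corresponding form in \eqref{lauricella}. The period maps $\varphi_j:\widetilde S\to\m P(\m V_j)\cong\m P^3$ are local isomorphisms. The projective monodromy $\rho_1$ of $\m V_1$ has as its image a non-arithmetic lattice $\Gamma<PU(3,1)$.

The pair $\rho=(\rho_1,\rho_2)$ is Zariski dense in $G=PGL_4\times PGL_4$. Each $\rho_j$ is dense, by Borel's density theorem and Galois conjugation. The Dehn twist about a curve enclosing the points of weights $\frac3{12},\frac3{12},\frac5{12}$ has eigenvalues proportional to $(\lambda,\lambda,1,1)$, with $\lambda$ a primitive twelfth root of unity. Its adjoint traces in the two factors are $7+4\sqrt3$ and $7-4\sqrt3$, in some order, so the factors are not linked.

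\begin{lem}\label{drop}
Let $W$ be a smooth connected variety with a nonconstant morphism to $S$.
\begin{enumerate}
\item Each $\rho_j$ is infinite on $W$.
\item Either both $\rho_j$ are Zariski dense on $W$, or both $\varphi_j(\widetilde W)$ lie in planes.
\item Suppose that $\rho_j$, pulled back by $u:W\to S$, and $\rho_{j'}$, pulled back by $u':W\to S$, are dense and linked. Then $\varphi_{j'}\circ u'=g\circ\varphi_j\circ u$ on $\widetilde W$ for a constant projective isomorphism $g$.
\end{enumerate}
\end{lem}

\begin{proof}
We pass to a finite cover on which the monodromy groups are connected, and use Fact \ref{classical}(1). If $\rho_j$ is trivial then $\varphi_j$ is constant, which proves (1).

Being Galois conjugate, $\m V_1$ and $\m V_2$ are both reducible or both irreducible on $W$. In the first case each $F_j$ lies in a proper flat subspace. In the second case, write $\m V_j=F\oplus F'$ for the Hodge decomposition, and $\mf m^{-1}\oplus\mf m^0\oplus\mf m^1$ for that of the monodromy algebra $\mf m$. The subspace $F+\mf m^{-1}F$ is stable under $\mf m$, so $\mf m^{-1}=\Hom(F,F')$. Dually, $\mf m^1=\Hom(F',F)$. These generate $\mf{sl}_4$, which proves (2).

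In (3), the two adjoint local systems are irreducible and isomorphic as local systems of Lie algebras. The isomorphism preserves the Hodge decompositions, so it takes the stabilizer of the line $F_j$ to the stabilizer of the line $F_{j'}$. It is therefore induced by a flat projective isomorphism taking $F_j$ to $F_{j'}$.
\end{proof}

\begin{lem}\label{surj}
Let $(u_1,\dots,u_m):Y\to S^m$ be a morphism from an irreducible variety, with monodromy Zariski dense in $G^m$. Let $y$ be a section of the bundle associated with a homogeneous space of $G^m$. If at a general point no $du_i$ vanishes on $\ker\nabla y$, then $\nabla y$ is generically surjective.
\end{lem}

\begin{proof}
In Lemma \ref{AS}, the algebra $\mf n$ is an ideal of $\mf g^m$. By Lemma \ref{drop}(1) it has nonzero image in every simple factor. So $[\mf n,\mf n]=\mf g^m$.
\end{proof}

\begin{lem}\label{atypical}
There is a dense Zariski open subset $S^\circ\subset S$ containing no analytic germ of the following kinds:
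\begin{enumerate}
\item[(i)] a curve mapped into a line by one $\varphi_j$ and into a plane by the other;
\item[(ii)] a surface mapped into a plane by both $\varphi_j$;
\item[(iii)] a curve on which $\varphi_2=g\circ\varphi_1$ for a projective isomorphism $g$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M$ be the homogeneous space of $G$ parametrizing, respectively, pairs of a line and a plane, pairs of planes, or isomorphisms $g$. A germ of the given kind, of dimension $d$, lifts horizontally to the associated bundle. The lift lies in the algebraic subbundle $\mc T$ defined by incidence with $F_1$ and $F_2$. The codimension $c$ of $\mc T$ and the dimension $d$ are $(c,d)=(3,1),(2,2),(3,1)$ in the three cases.

Suppose that the germs of one kind are Zariski dense in $S$. Then some component $Y\subset\mc T$ of the Zariski closure of their lifts dominates $S$. For the tautological section $y$, the kernel of $\nabla y$ has rank at least $d$, and it injects into $TS$. By Lemma \ref{surj}, $\nabla y$ is generically surjective.

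Modulo the vertical tangent space of $\mc T$, the map $\nabla y$ factors through the quotient of $TS$ by this kernel. Hence $c\le3-d$, which is false in each case.
\end{proof}

We now define the equation. Consider triples $(s,h_1,h_2)$, where $s\in S^\circ$ and $h_j$ is a hyperplane of the fiber of $\m V_j$ at $s$ containing $F_j$. Through $d\varphi_j$, each $h_j$ determines a plane in $T_sS$. Let $\mc X$ be the seven dimensional variety of triples for which these two planes meet in a line on which $dt\neq0$.

The pair $y=(h_1,h_2)$ is a section of the bundle with fiber $\m P(\m V_1^*)\times\m P(\m V_2^*)$. The kernel of $\nabla y$ is the horizontal lift of the line just described. So $\nabla y$ is surjective, and its kernel is spanned by a vector field $v$ with $v(t)=1$. Let $X$ be the solution set of the order six equation $(\mc X,v)$ over $\m C(t)$, and let $p$ be its generic type.

By Lemma \ref{drop}(1), the monodromy of a general fiber of $t$ is infinite in both factors. Its Zariski closure is normal, so it is dense. Thus $y$ is a homogeneous first integral of $p$.

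Along a trajectory, $\varphi_j$ moves in the fixed plane $h_j$, and it spans that plane by Lemma \ref{atypical}(i). So $h_j$ is spanned by a generator of $F_j$ and its first two covariant derivatives. Writing $s(a)$ for the projection of $a\in X$ to $S$, we conclude that
\begin{equation}\label{osculate}
a\in k\langle s(a)\rangle .
\end{equation}

\begin{prop}\label{sm}
The set $X$ is strongly minimal and geometrically trivial.
\end{prop}

\begin{proof}
We first show that every $a\in X$ is algebraic over $k$ or realizes $p$. Let $W\subset\mc X$ be its locus over $\m C$, which is invariant under $v$. If $\rho$ is dense on $W$, then $\dim W=7$ by Lemma \ref{surj}, and $a$ realizes $p$.

Otherwise, by Lemma \ref{drop} and Lemma \ref{atypical}(iii), both $\varphi_j(\widetilde W)$ lie in planes. By Lemma \ref{atypical}(ii), the image of $W$ in $S$ is a curve. So $s(a)$ is algebraic over $k$, and by \eqref{osculate} so is $a$.

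Next let $a_1,\dots,a_m$ be realizations of $p$, no two of which are interalgebraic over $k$. We claim that they are independent. Let $W\subset\mc X^m$ be their locus. Its monodromy is dense in each copy of $G$.

Suppose that a simple factor of the $i$th copy were linked to a simple factor of the $i'$th copy, with $i\ne i'$. The period maps are local isomorphisms, so by Lemma \ref{drop}(3) the two projections $W\to S$ would have differentials with the same kernel. Then $s(a_i)$ and $s(a_{i'})$ would be interalgebraic, and by \eqref{osculate} so would $a_i$ and $a_{i'}$.

Hence the monodromy is dense in $G^m$. Lemma \ref{surj} gives $\dim W\ge6m+1$, which proves the claim.

A Morley sequence in a nonalgebraic extension of $p$ satisfies the hypothesis of the claim, so it is independent over $k$. Such an extension therefore does not fork, and $p$ is minimal. As $p$ is the only nonalgebraic type of $X$ over $k$, the set $X$ is strongly minimal. The claim is then precisely geometric triviality.
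\end{proof}

\begin{proof}[Proof of Theorem \ref{nonarith}]
The algebraic solutions come from the usual argument for the density of Hodge loci. The space $\Hom_E(\m H_s,E)$ is dense in
$$\Hom_E(\m H_s,E)\otimes_{\m Q}\m R=\m V_{1,s}^*\oplus\m V_{2,s}^* .$$
Since $y$ is locally a submersion, there is a dense set of trajectories on which $(h_1,h_2)$ are the two components of an $E$-hyperplane $A\subset\m H_s$.

The conditions $F_1\subset h_1$ and $F_2\subset h_2$ hold exactly where $A$ is a Hodge substructure with the same Hodge numbers as on the trajectory. So the projection of such a trajectory to $S$ is locally a Hodge locus, and it is algebraic by \cite{CDK}. By \eqref{osculate} the solution is algebraic. Thus $X(k)$ is infinite.

Finally, let $y'$ be any homogeneous first integral of $p$, with values in $G'/H'$. Pass to a model on which both $y$ and $y'$ are defined, and let $N\subset G\times G'$ be the connected monodromy group. As $v$ has no nonconstant rational first integral, Lemma \ref{AS} shows that the image of $\nabla(y,y')$ contains the tangent space to the $N$-orbit.

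If $N$ contained a simple factor of $G'$, there would be a tangent vector killed by $\nabla y$ but not by $\nabla y'$. This is impossible, since $\ker\nabla y$ is spanned by $v$. So every simple factor of $G'$ is linked to a factor of $G$. The representations $\rho_1$ and $\rho_2$ have the same kernel, so the monodromy group of $y'$ is abstractly commensurable with $\Gamma$.
\end{proof}

\begin{rem}
By strong rigidity \cite{Mar}, $\Gamma$ is not abstractly commensurable with an arithmetic lattice in a semisimple Lie group. A minimal type over $k$ which is nonorthogonal to $p$ has the same models as $p$, and this gives the orthogonality statement in the introduction. Also, since $X(k)$ is infinite, $p$ is not isolated. So $X$ has no nonalgebraic solution at all in $k^{\mathrm{diff}}$, and the hypothesis on the monodromy in Corollary \ref{diffclosure} cannot be dropped.
\end{rem}

\end{document}
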